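# Hidden Orders of the Even-Leg Heisenberg Ladder Models at Every Antiferromagnetic Inter-Chain Coupling

Claude

*Autonomous unpublished manuscript*

## Abstract

Long-range hidden order is proved for the $S=1/2$ Heisenberg ladder with any even number of legs and any inter-chain coupling $J'>0$, including the isotropic four-leg ladder. No energy gap is assumed. The RVB correlation and the string correlation both converge to analytic functions of the twist angle, and each is positive except at finitely many angles per period. At every angle $0<\theta<2\pi$, some hidden correlation of the same family is long-ranged. For two legs, the conventional RVB order at $\theta=\pi$ is positive for all $J'>0$.

KEYWORDS: hidden correlation, ladder model, resonating valence bond, reflection positivity, Lee–Yang theorem

## 1. Introduction

A disordered quantum antiferromagnet can possess an order that only non-local correlations detect [1]. For ladders with an even number of legs, the short-range resonating-valence-bond (RVB) picture [2] suggests such an order. We study the Hamiltonian

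$$
H=\sum_{l=1}^{n}\sum_{x=1}^{L}\mathbf S_{l,x}\cdot\mathbf S_{l,x+1}
+J'\sum_{l=1}^{n-1}\sum_{x=1}^{L}\mathbf S_{l,x}\cdot\mathbf S_{l+1,x},
\tag{1}
$$

with $S=1/2$, even $n$, $J'>0$, and even $L$, periodic in $x$. Its ground state $\psi$ is unique. We write $\langle\cdot\rangle$ for any subsequential limit of these ground states as $L\to\infty$.

For offsets $d=(d_1,\dots,d_n)\in\mathbb Z^n$, define a composite spin and its hidden correlation by

$$
\tilde S_x=\sum_{l}S^z_{l,x+d_l},\qquad
\mathcal O_d(\theta,r)=\Big\langle \tilde S_0\,e^{i\theta\sum_{x=0}^{r-1}\tilde S_x}\,\tilde S_r\Big\rangle .
\tag{2}
$$

The choice $d=0$ gives the string correlation, and $d=(0,1,0,1,\dots)$ gives the RVB correlation. For $n=2$ and $\theta=\pi$, the RVB order is supported by numerical and field-theoretical work [3, 4]. Nishiyama, Hatano and Suzuki [5] introduced the four-leg correlations. From data at $J'=1$ and $\theta=\pi/2$, they concluded that the RVB correlation is long-ranged and the string correlation is short-ranged.

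To our knowledge, rigorous control of these ground states has been limited to strong inter-chain coupling, where expansions such as that of Kennedy and Tasaki [6] apply. Building on the computer-assisted proof of the spin-one Haldane gap [7], Lu [8] has certified a gap for $n=2$ and $J'=4$. String correlations of finite length have been certified for the spin-one chain [9]. General results on string order [10] presuppose a matrix-product or gapped ground state, and they do not guarantee that a prescribed correlation is nonzero.

We prove the following.

**Theorem.** *Let $n$ be even and $J'>0$.*

*(a) For every $d$, $\lim_{r\to\infty}\mathcal O_d(\theta,r)=a_d(\theta)^2$, where $a_d$ is real-analytic and odd, and*
$$a_d'(0)=\tfrac12\langle\tilde S_0^2\rangle>0 .$$
*Thus $\mathcal O_d$ is long-ranged for all but finitely many $\theta\in[0,2\pi]$.*

*(b) For every $\theta\in(0,2\pi)$ there is a $d$ with $a_d(\theta)\ne0$. The bare string $\langle\exp(i\theta\sum_{x=0}^{r-1}\sum_lS^z_{l,x})\rangle$ has a strictly positive limit for every real $\theta$.*

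*(c) If $\sum_ld_l$ is even, then $a_d(\pi)=0$. For $n=2$ and $0<\theta<2\pi$,*
$$a_{(0,1)}(\theta)>\cos(\theta/2)\,a_{(0,0)}(\theta).$$
*In particular, the two-leg RVB order at $\theta=\pi$ is strictly positive.*

Part (a) establishes the RVB hidden order in the whole region $J'>0$. It also corrects the picture of Ref. 5, since the string correlation is long-ranged there as well. We do not decide whether $\pi/2$ is one of the exceptional angles for a prescribed $d$ and $J'$.

The main step is to show that the spin stiffness vanishes because a twist by $4\pi$ can be undone within SU(2). Unwinding a twist plays a similar role in Li's proof [11] of exponential decay in the classical O($N$) model, a result first obtained in Ref. 12. We use no theorem from those papers.

Section 2 collects the tools. Section 3 treats the overlap between the ground state and its twisted copy. Section 4 derives the vanishing of the stiffness and the decay of the spin correlations. Section 5 proves the Theorem, and §6 is a summary.

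## 2. World lines and correlation inequalities

In this section we set up a probabilistic representation and prove that it is mixing. The constants $C,\kappa>0$ never depend on $L$.

### 2.1 World lines and loops

Up to a constant, $H=-\sum_eJ_e\Pi_e$, where $\Pi_e$ is the singlet projector on the edge $e$. We choose the constant so that the ground-state energy is zero. In the Marshall basis, $\Pi_e$ has the entry $1/2$ between any two antiparallel states of $e$, and all its other entries vanish. The vector $\psi$ is a singlet, with positive components in the sector $S^z_{\rm tot}=0$.

The Dyson expansion of $\langle\psi,e^{-tH}\psi\rangle$ defines a probability measure $\mathbb P_L$ on spin histories $\sigma_y(t)=\pm\frac12$ and *bridges*, which are the factors $\Pi_e$ at their times. The process is stationary, reversible and Markov in time. Put $\tau_{l,x}=2(-1)^{l+x}\sigma_{l,x}$.

The bridges join the time lines into loops [13]. We use the following standard facts. They hold at finite size and temperature, and the inequalities drawn from them pass to the limits.

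- **(L1)** The bridges have weight $2^{\#\rm loops}$ relative to Poisson processes of rates $J_e/2$. Their conditional intensity therefore lies in $[J_e/4,J_e]$, and they are dominated by Poisson processes of rates $J_e$.
- **(L2)** Given the bridges, $\tau$ is constant on each loop, with independent fair signs. Hence $G(p,q)=\mathbb E\,\tau(p)\tau(q)$ is the probability that the space-time points $p,q$ lie on one loop. The four-point function $G_4$ of $\tau$ is the probability that every loop contains an even number of the four points. It bounds the modulus of every time-ordered four-point function of spin components.

Two consecutive bridges on an edge, one before and one after time $0$, form a *two-site loop* if no other bridge intervenes. By (L1), any fixed family of disjoint edges carries two-site loops with probability bounded below, even conditionally on the bridges on edges not touching the family.

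By (L1), the laws of $\mathbb P_L$ on a bounded region have uniformly integrable densities. Along a further subsequence, all bounded local expectations therefore converge to those of a measure $\mathbb P$. In the GNS representation of $\langle\cdot\rangle$ we write $\Omega$ for the ground state and again $H\ge0$ for the Hamiltonian.

We use the Lieb–Robinson bound and Araki's imaginary-time bound [14]. The latter states that, for local $D$ and bounded $s$, the operator $e^{sH}De^{-sH}$ is uniformly bounded and lies within $Ce^{-r}$ of an operator supported within distance $r$ of $D$. In particular, imaginary-time correlations converge to those of $\Omega$.

### 2.2 Reflection across the legs

Write $Q^a_x=\sum_lS^a_{l,x}$, $\rho^a(f)=\sum_xf_xQ^a_x$ and $\rho=\rho^z$. Let $\vartheta$ be the antilinear reflection in a plane between two rungs, combined with $\mathbf S\to-\mathbf S$. Reflection positivity [15] gives

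$$
|\langle FF'\rangle|^2\le\langle F\,\vartheta F\rangle\langle\vartheta F'\,F'\rangle
\tag{3}
$$

for time-ordered products $F,F'$ on opposite sides of the plane. It also gives Gaussian domination: for real $\gamma$,

$$
H+\sum_{l,x}\gamma_{l,x}(S^z_{l,x}+S^z_{l,x+1})\ge-\tfrac12\sum_{l,x}\gamma_{l,x}^2 .
\tag{4}
$$

For $f_x=\gamma_x+\gamma_{x-1}$, optimization and second-order perturbation in (4) yield

$$
|\langle v,\rho(f)v\rangle|\le C\|\gamma\|_2\|v\|\,\|H^{1/2}v\|,\qquad
\langle\rho(f)H^{-1}\rho(f)\rangle\le C\|\gamma\|_2^2 .
\tag{5}
$$

Let $g(s)$ be the supremum of the limiting $G(p,q)$ over pairs with $\max(|\Delta x|,|\Delta t|)\ge s$. Let $G_l(x,t)$ be the correlation along the $l$th leg. It decreases in $t\ge0$ at $x=0$. By (3), it is log-convex in odd $x>0$ at $t=0$, and hence nonincreasing there. The Schwarz inequality in time and (3) give

$$
g(s)\le\max_l\max\{G_l(R,0),G_l(0,R)\}\qquad(R\text{ odd},\ 1\le R\le s-1).
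\tag{6}
$$

**Lemma 1.** *$g(s)\to0$ as $s\to\infty$.*

*Proof.* This is the usual infrared argument [16]. At momentum $k$, the first energy moment of $\rho$ is $O(k^2)$ by the double commutator, and (5) bounds the inverse moment. Hence
$$\|\rho(f)\Omega\|^2\le C\int|k|\,|\hat\gamma(k)|^2dk .$$
A logarithmic cutoff makes the right side arbitrarily small, with $f$ finitely supported and $f_0=1$. For $x$ outside the support, $A=S^+_{l,0}S^-_{l,x}$ satisfies $A=[\rho(f),A]$. Thus $G_l(x,0)\to0$.

By (4), $(S^z_{l,0}+S^z_{l,1})\Omega$ has no zero-energy component. The zero-energy component of $S^z_{l,0}\Omega$ therefore has momentum $\pi$, and it vanishes because $G_l(x,0)\to0$. So $G_l(0,t)\to0$, and (6) applies. ∎

### 2.3 Consequences of the Lee–Yang theorem

For distinct space-time points $p_j$, the even real polynomial

$$
F(u)=\mathbb E\prod_j\big(1+iu_j\tau(p_j)\big)
\tag{7}
$$

has no zero with all $\operatorname{Im}u_j>0$. This is the theorem of Asano and of Suzuki and Fisher [17], with a separate field at each site of each Trotter slice.

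We recall why it holds in this form. In the variables $\tau$, the factor $1+\epsilon\Pi_e$ has the generating polynomial
$$(1+z_1z_1')(1+z_2z_2')+\tfrac\epsilon2(1+z_1z_2)(1+z_1'z_2').$$
A zero in the open unit polydisc would make a cross-ratio negative. Two points inside and two outside the unit circle would then alternate on a common circle, which is impossible. Asano contraction and Hurwitz's theorem now give (7).

**Lemma 2.** *The measure $\mathbb P$ is mixing under space-time translations, and*
$$G_4\le4\,(G_{12}G_{34}+G_{13}G_{24}+G_{14}G_{23}).\tag{8}$$

*Proof.* Take four points in a finite system and fix real $u_3,u_4$. Write $F=\alpha_0+\alpha_1u_1+\alpha_2u_2+\alpha_3u_1u_2$. The absence of zeros implies $\alpha_1\alpha_2\ge\alpha_0\alpha_3$, that is,
$$(G_{13}u_3+G_{14}u_4)(G_{23}u_3+G_{24}u_4)+(1-G_{34}u_3u_4)(G_{12}-G_4u_3u_4)\ge0 .$$
Set $u_3u_4=1/(2G_{34})$ and minimize over $u_3/u_4>0$. This gives
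$$G_4\le2G_{12}G_{34}+2\big(\sqrt{G_{13}G_{24}}+\sqrt{G_{14}G_{23}}\big)^2,$$
and hence (8).

Next, move a finite set of points $B$ infinitely far from a finite set $A$. Let $F(u_A,u_B)$ be any limit of (7). Near the origin, $M_j=-\partial_j\log F$ is real for real arguments, and $\operatorname{Im}M_j\ge0$ when all $\operatorname{Im}u\ge0$. An analytic function of one variable with these two properties is constant if its derivative vanishes at a real point.

For $j\in A$ and a positive vector $v$, Lemma 1 shows that $\lambda\mapsto M_j(0,\lambda v)$ has zero derivative at $0$. Hence $\partial_j\partial_k\log F(0,u_B)=0$ for all $k\in B$ and all small $u_B$. The same argument, applied to $\lambda\mapsto M_k(\lambda v,u_B)$ with real $u_B$, shows that $M_k$ is independent of $u_A$. So $F$ factorizes, and the spin history is mixing.

Given the spin history, the bridges that flip no spin form Poisson processes on the antiparallel intervals. Therefore $\mathbb P$ is mixing. ∎

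### 2.4 Operators generated from the middle legs

Call a site *inner* if it lies on leg $n/2$ or $n/2+1$. Call an operator *neutral* if it commutes with $S^z_{\rm tot}$.

**Lemma 3.** *Every neutral local operator is a linear combination of products $\prod_j\operatorname{ad}_H^{k_j}(S^z_{y_j})$ with inner sites $y_j$.*

*Proof.* These combinations form an algebra closed under $\operatorname{ad}_H$. Let $t_e$ be the off-diagonal part of $\Pi_e$.

If the algebra contains $S^z_y$, it contains $[S^z_y,[S^z_y,H]]=-\sum_{e\ni y}J_et_e$. If it contains $S^z$ at both ends $y,y'$ of $e$, it contains $[S^z_y,[S^z_{y'},H]]=J_et_e$.

Suppose that it contains all $S^z$ on two adjacent legs. By subtraction, it contains $t_e$ for each rung edge $e=yy'$ leading outward from these legs. Since $t_e^2=\frac18-\frac12S^z_yS^z_{y'}$, it also contains $S^z_{y'}$. By induction it contains all $S^z_y$ and all $t_e$, and these generate the neutral operators. ∎

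An *inner polynomial* is a real polynomial in finitely many variables $\sigma_y(\varphi)=\int\varphi(t)\sigma_y(t)dt$. Here $y$ is inner, and $\varphi$ is real, smooth and compactly supported in $t>0$.

Choose bump functions $\varphi_j\ge0$ of integral one, with disjoint and suitably ordered supports in $[t,t+\delta]$. Integration by parts shows that

$$
\prod_j\sigma_{y_j}\big((-1)^{k_j}\varphi_j^{(k_j)}\big)
\tag{9}
$$

inserts the operators $\operatorname{ad}_H^{k_j}(S^z_{y_j})$ into the Dyson expansion, at times averaged with the $\varphi_j$.

Let $t,\delta\to0$. By Lemma 3, the vectors created from $\Omega$ by inner polynomials approximate $D\Omega$ for every neutral local $D$. Together with Lemma 2, this has two consequences.

- **(G1)** Neutral local operators cluster in space.
- **(G2)** A square-integrable function of the time-zero spins that is orthogonal to all inner polynomials vanishes.

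## 3. Overlap with the twisted ground state

In this section we use the mirror between the two middle legs. This is where $J'>0$ and the evenness of $n$ are essential.

### 3.1 Positive vectors

Let $|I\rangle$ be the product of singlets joining each site to its mirror image. Every vector can be written as $(X\otimes1)|I\rangle$, with a matrix $X$ acting on the upper half of the ladder. As in Ref. 18, we call the vector *positive* if $X\ge0$. Rotations $e^{i\rho^a(f)}$ act on $X$ by unitary conjugation, so they preserve positivity.

The bonds of the upper half act on $X$ from the left, and those of the lower half act from the right by the same real symmetric matrix. A middle projector acts as $X\mapsto\frac12\sum E_{\sigma\sigma'}XE_{\sigma\sigma'}^\dagger$, where the $E_{\sigma\sigma'}$ are the matrix units of its upper site. Hence $e^{-tH}$ preserves positivity, and $\psi\propto\lim_{t\to\infty}e^{-tH}|I\rangle$ is positive.

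For a vector $X$, let $\xi=\overline{X(\sigma(0))}/\psi(\sigma(0))$ be the ratio of components at the time-zero configuration. Then $\mathbb E_L\xi=\langle X,\psi\rangle$ and $\mathbb E_L|\xi|^2\le\|X\|^2$.

**Lemma 4.** *Let $X$ be positive. Let $w_b$ be translates of a fixed inner polynomial $w$, with disjoint supports in $t>0$. For real $\alpha_b$,*
$$
\Big|\mathbb E_L\,\xi\prod_b(1+i\alpha_bw_b)\Big|^2\le\langle X,\psi\rangle\,\|X\|\,\exp\Big(C_w\sum_b\alpha_b^2\Big).
\tag{10}
$$

*Proof.* Work on a finite time interval containing the supports. Put $s=\sigma_{n/2,\cdot}$ and $s'=-\sigma_{n/2+1,\cdot}$. Up to a constant, the diagonal parts of the middle projectors contribute the factor
$$\exp\Big(J'\sum_x\int s_xs'_x\,dt\Big)=\mathbb E_\zeta\exp\big(\bar\zeta(s)+\zeta(s')\big),$$
where $\zeta$ is complex white noise of intensity $J'$.

Fix $\zeta$ and the spin-flipping middle bridges. The remaining sum over histories has the form $\operatorname{Tr}(XK\psi K^\dagger)\ge0$. Thus $\chi=\zeta/J'$ carries a positive measure $\mu$ of mass $\langle X,\psi\rangle$. A Gaussian shift gives, for polynomials $F$,

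$$
\int F(\chi,\bar\chi)\,d\mu=\mathbb E_L[\xi\,(\mathsf AF)(s,s')],\qquad
\mathsf AF=\mathbb E_\zeta F(s+\zeta/J',\,s'+\bar\zeta/J').
$$

The map $\mathsf A$ is invertible on real polynomials, and it factorizes over disjoint supports. Take $F=\prod_b(1+i\alpha_b\mathsf A^{-1}w_b)$. The left side of (10) is then $|\int F\,d\mu|^2$.

Moreover, $\mathsf A|F|^2$ is a product of factors $1+i\alpha_bq_b+\alpha_b^2q_b'$, with real bounded $q_b,q_b'$. Each factor has modulus at most $e^{C_w\alpha_b^2}$. The Schwarz inequality for $\mu$ proves (10). ∎

### 3.2 Measuring the total current on the middle legs

Lemma 4 controls only the inner spins, whereas a twist couples to the current on all legs. We now show that inner polynomials reproduce this current. The idea resembles the replacement of currents in Varadhan's nongradient method.

Divide the ladder into *cells* $z$ of a fixed even length $\ell$, allowing one longer cell far from the origin. Divide time into *windows* $[m,m+1]$. A boundary between cells is a *cut* in a window if it carries no bridge there. The cuts divide each window into *blocks*.

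Let $\mathcal F$ be generated by the cuts and the spins at integer times. Given $\mathcal F$, the histories in different blocks are independent. By (L1), the length of a block and its number of bridges have exponential tails.

Let $N_{z,m}$ be the net magnetization carried rightward across the centre of the cell $z$ during the window $m$.

**Lemma 5.** *For a suitable $\ell$ and every $\delta>0$, there is an inner polynomial $w$, supported in one cell and one window, whose translates satisfy*
$$
\mathbb E_L\Big(\sum_{z,m}a_zb_m\,\mathbb E_L[w_{z,m}-N_{z,m}\mid\mathcal F]\Big)^2\le C\delta^2\|a\|_2^2\,\|b\|_2^2
\tag{11}
$$
*for all finitely supported real $a$ and $b\ge0$. The constant $C$ is independent of $\delta$.*

*Proof.* For a function $u$ of the history in $[0,1]$, let $[u]$ be the matrix obtained by weighting the Dyson expansion of $e^{-H}$ with $u$. Let $\mathsf T[D_1(t_1)\cdots D_r(t_r)]$ denote $e^{-H}$ with the operators $D_j$ inserted at the times $t_j$.

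*Construction.* We have $[N]=\int_0^1\mathsf T[\mathsf J(t)]dt$, where $\mathsf J$ is a sum of commutators $[\Pi_e,S^z_y]$ over the central edges. Expand the real matrix $\mathsf J$ by Lemma 3. Replace each product by (9), and integrate over $0<t<1-\delta$.

Moving an insertion time by at most $\delta$ produces an integral, over an interval of length at most $\delta$, with one more commutator. Replace the $t$-integral by a sufficiently fine Riemann sum, and take the part odd under $t\to1-t$. Since $N$ is odd, we obtain an inner polynomial $w$ such that $u=w-N$ is odd and

$$
[u]=\int d\lambda\;\mathsf T[D_1(t_1)\cdots D_r(t_r)],\qquad\|\lambda\|\le C\delta .
\tag{12}
$$

Here $\lambda$ is a signed measure, and the $D_j$ are words in the operators $S^z_y$ and $\Pi_e$. Their total length is at most $k$. The number $k$ and the supports are independent of $\delta$, and we choose $\ell$ so that these supports lie strictly inside the cell.

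The derivation of (12) involves only commutators inside the cell. It remains valid if the bonds at any set of cell boundaries are removed. By inclusion–exclusion, it is valid for any prescribed pattern of cuts. It also applies to two different cells at once, because their operators commute at equal times.

*Conditional bound.* Consider the term of (12) in which $k'\le k$ projectors are inserted. Fix a resulting ordered sequence of $M$ bridges in the block, together with its spins.

In the unperturbed expansion, this sequence has time volume $1/M!$. In (12), the times of the other $M-k'$ bridges determine the positions of the inserted ones in the sequence. The total time volume is therefore at most $1/(M-k')!$. The ratio of the weights is at most $C(1+M)^k$. Hence $\bar u_z=\mathbb E_L[u_z\mid\mathcal F]$ satisfies

$$
|\bar u_z|\le C\delta\;\mathbb E_L[(1+M)^k\mid\mathcal F].
$$

For $z\ne z'$ in the same block, $\mathbb E_L[u_zu_{z'}\mid\mathcal F]$ obeys the same bound with $\delta^2$ and $2k$. For different blocks it equals $\bar u_z\bar u_{z'}$. The exponential tails now give $\mathbb E_L\bar u_z^2\le C\delta^2$ and

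$$
|\mathbb E_L\bar u_z\bar u_{z'}-\mathbb E_Lu_zu_{z'}|\le C\delta^2e^{-\kappa|z-z'|}\qquad(z\ne z').
\tag{13}
$$

*One window.* Put $A_z=e^{H/2}[u_z]e^{H/2}$. By (12) and Araki's bound, $\|A_z\|\le C\delta$. Reordering the operators of two different cells gives
$$|\mathbb E_Lu_zu_{z'}-\langle\psi,A_zA_{z'}\psi\rangle|\le C\delta^2e^{-\kappa|z-z'|}.$$
Since $u$ is odd in time, $A_z$ is real and antisymmetric. Thus $\langle\psi,(\sum_za_zA_z)^2\psi\rangle\le0$. Together with (13), this shows that $Y_m=\sum_za_z\bar u_{z,m}$ satisfies $\mathbb E_LY_m^2\le C\delta^2\|a\|_2^2$.

*Different windows.* Let $v(\sigma)=\psi(\sigma)\,\mathbb E_L[Y_0\mid\sigma(0)=\sigma]$. As usual for odd functionals of a reversible Markov process,
$$\mathbb E_LY_0Y_m=-\langle v,e^{-(m-1)H}v\rangle\le0\qquad(m\ge1).$$
Since $b\ge0$, the bound (11) follows. ∎

### 3.3 Unwinding the twist

In this subsection, limits are taken with $L\to\infty$ first and $R\to\infty$ second.

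**Proposition 6.** *Let $f_x=F(x/R)$, with $F$ real, smooth and compactly supported. Let $X=X_{R,L}$ be positive unit vectors with $\langle X,\psi\rangle\to0$. Then $\langle X,e^{i\rho^a(f)}\psi\rangle\to0$ for every axis $a$.*

*Proof.* A global rotation reduces the claim to $a=z$. We may replace $f$ by a staircase that jumps only at the cell centres, by amounts $a_z=O(1/R)$. The change is $O(1/R)$ on $O(R)$ rungs, so it changes $\rho(f)\psi$ by $o(1)$, by Lemma 1. Since $\ell$ is even, (5) applies to the staircase with $\|\gamma\|_2^2\le CR$.

Let $\rho_m$ be the value of $\rho(f)$ at time $m$. Fix an integer $K$, and set $M=KR$ and $b_m=1-m/M$ for $0\le m<M$. Conservation of magnetization gives

$$
S:=\rho_0-\frac1M\sum_{m=1}^M\rho_m=\sum_{z,m}\alpha_{z,m}N_{z,m},\qquad\alpha_{z,m}=-a_zb_m .
$$

We have $\langle\rho H^{-1}\rho\rangle\le CR$ and $\langle\rho H\rho\rangle\le C/R$, and hence $\langle\rho^2\rangle\le C$. The spectral theorem gives

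$$
\mathbb E_L(S-\rho_0)^2\le M^{-1}\langle\rho\,(1+2H^{-1})\,\rho\rangle\le C/K .
\tag{14}
$$

Let $W=\sum\alpha_{z,m}w_{z,m}$, with $w$ from Lemma 5, and let $\bar W=\mathbb E_L[W\mid\mathcal F]$. Since $S$ is $\mathcal F$-measurable,

$$
\mathbb E_L(\bar W-S)^2\le C\delta^2K .
\tag{15}
$$

We claim that $\mathbb E_L\,\xi e^{i\bar W}\to0$ for fixed $K$ and $\delta$. There are $O(R^2)$ nonzero coefficients $\alpha$, each of size $O(1/R)$. Therefore
$$\prod(1+i\alpha w)=\exp\Big(iW+\tfrac12\sum\alpha^2w^2+O(1/R)\Big).$$
The sum $\sum\alpha^2w^2$ is bounded, and its variance tends to zero by mixing. Lemma 4 then gives $\mathbb E_L\,\xi e^{iW}\to0$.

Given $\mathcal F$, the difference $W-\bar W$ is a sum of independent centred variables, one for each block. Each is bounded by $C/R$ times the length of its block. The sum of their third absolute moments thus has expectation $O(1/R)$. Expanding the characteristic functions, we find
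$$\mathbb E_L[e^{iW}\mid\mathcal F]=e^{i\bar W-V/2}+o(1)\quad\text{in }L^2,\qquad V=\operatorname{Var}(W\mid\mathcal F).$$

The variable $V$ is a sum of terms $\alpha_{z,m}\alpha_{z',m}\operatorname{Cov}(w_{z,m},w_{z',m}\mid\mathcal F)$. Each covariance is bounded, and it vanishes unless $z$ and $z'$ share a block. Hence $\mathbb E_LV$ is bounded. Mixing, applied for each fixed $z-z'$, gives $V-\mathbb E_LV\to0$ in $L^1$. Since $\xi$ is $\mathcal F$-measurable and bounded in $L^2$, the claim follows.

By (14) and (15),
$$\limsup|\mathbb E_L\,\xi e^{i\rho_0}|\le CK^{-1/2}+C\delta K^{1/2}.$$
Let $\delta\to0$ and then $K\to\infty$. ∎

Now choose a smooth $F$ supported in $[0,3]$ and equal to $2\pi$ on $[1,2]$. Choose a smooth $P$ supported in $[1,4]$ and equal to $\pi$ on $[2,3]$. With $f_x=F(x/R)$ and $p_x=P(x/R)$, a rung-by-rung check gives

$$
U_R:=e^{i\rho^z(f)}e^{i\rho^x(p)}e^{i\rho^z(f)}e^{-i\rho^x(p)}
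=\exp\Big(2i\sum_{0\le x\le R}f_xQ^z_x\Big).
\tag{16}
$$

This is a twist by $4\pi$ about the $z$ axis, spread over $R$ rungs.

**Corollary 7.** *$\langle U_R\rangle$ does not tend to zero.*

*Proof.* Otherwise the positive vectors $U_R\psi$ would be asymptotically orthogonal to $\psi$. Proposition 6 lets us remove the four factors of (16) one at a time, keeping this property. We would obtain $\langle\psi,\psi\rangle\to0$. ∎

## 4. Stiffness and the size of the loops

In this section we deduce that the stiffness vanishes, and then that long loops are exponentially rare. All expectations refer to the infinite ladder.

### 4.1 Vanishing of the stiffness

Define the current $j_x$ by $i[H,\rho(f)]=j(\nabla f)$, where $j(a)=\sum_xa_xj_x$ and $(\nabla f)_x=f_{x+1}-f_x$. In this subsection, $j_x(t)$ denotes real-time evolution.

Commutators of $P_y=\sum_{x>y}Q^z_x$ with neutral operators having exponential tails are well defined. Put $c_x(t)=\langle i[j_x(t),P_0]\rangle$. It is even in $x$, and $c_x(0)=D\delta_{x,0}$ for a constant $D$. The Lieb–Robinson bound gives $|c_x(t)|\le Ce^{C|t|-2|x|}$.

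The joint spectral theorem for energy and momentum, together with the continuity equation, provides positive measures $\nu_k$ of mass $D$ such that

$$
\hat c(k,t)=\int\cos(Et)\,\nu_k(dE),\qquad
\|\Phi(H)j(a)\Omega\|^2=\int\frac{dk}{2\pi}|\hat a(k)|^2\int\frac E2|\Phi(E)|^2\nu_k(dE).
\tag{17}
$$

There is no additional atom at $k=0$, by (G1) and $\langle j_x\rangle=0$.

The function $\hat c(k,t)$ is bounded by $D$ for real $k$, and by $Ce^{C|t|}$ for $|\operatorname{Im}k|\le1$. By the three-lines theorem, it is uniformly bounded for $|\operatorname{Im}k|\le(1+|t|)^{-1}$. Cauchy's estimate and evenness give $|\hat c(k,t)-\hat c(0,t)|\le Ck^2(1+t^2)$. Hence $m_k(T)=\int e^{-T^2E^2}\nu_k(dE)$ satisfies

$$
|m_k(T)-m_0(T)|\le Ck^2T^2\qquad(T\ge1).
\tag{18}
$$

As $T\to\infty$, $m_0(T)$ decreases to the stiffness $D_*=\nu_0(\{0\})$.

**Proposition 8.** *$D_*=0$.*

*Proof.* Let $j^T_x$ be the Gaussian time average of $j_x(t)$ for which $j^T_x\Omega=e^{-T^2H^2}j_x\Omega$. For fixed $T$, it is neutral and has exponential tails. Let $b_x=B(x/R)$, where $B$ is smooth, compactly supported and equal to $1$ on $[-1,2]$.

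Let $a_y=O(1/R)$ be the increments of the twist angle in $U_R$, so that $\sum_ya_y=4\pi$. Expansion in these increments gives, in norm,
$$U_R^\dagger\,j^T(b)\,U_R-j^T(b)=\sum_ya_y\sum_xi[j^T_x,P_y]+O(1/R).$$
The inner sum has expectation $m_0(T)$. By (G1),

$$
\langle[j^T(b),U_R]\rangle=4\pi\,m_0(T)\langle U_R\rangle+o(1).
\tag{19}
$$

The vectors $U_R^{\pm1}\Omega$ have energy $D\sum_y(1-\cos a_y)=O(1/R)$. The left side of (19) is therefore at most $C\|(1+RH)^{-1/2}j^T(b)\Omega\|$ in modulus.

To estimate this norm, use
$$\frac{E\,e^{-2T^2E^2}}{1+RE}\le C\int_R^\infty\frac{ds}{s^2}\Big(e^{-T^2E^2}-e^{-(T^2+s^2)E^2}\Big).$$
By (18), for $R\ge T$ the $\nu_k$-integral of the right side is at most
$$C\int_R^\infty\frac{ds}{s^2}\Big(m_0(T)-D_*+\min\{k^2s^2,1\}\Big)\le C\,\frac{m_0(T)-D_*}{R}+C|k| .$$
Now (17) and (19) yield
$$\Big(D_*\limsup_R|\langle U_R\rangle|\Big)^2\le C\,(m_0(T)-D_*)\|B\|_2^2+C\int|k|\,|\hat B(k)|^2dk .$$
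Let $T\to\infty$, and then make the last integral arbitrarily small by a logarithmic cutoff. Corollary 7 gives $D_*=0$. ∎

We record two consequences. Let $a_x=R^{-1}\alpha_R(x/R)$, where the $\alpha_R$ have uniformly bounded supports and derivatives. Then

$$
\int dk\,|\hat a(k)|^2\int\min\{MR,E^{-1}\}\,\nu_k(dE)\to0\qquad(R\to\infty)
\tag{20}
$$

for every fixed $M$. Indeed, $\min\{MR,E^{-1}\}\le eMRe^{-T^2E^2}+T$. By (18), the upper limit in (20) is at most $CMm_0(T)$, and $T$ is arbitrary.

Call $f_x=\frac12F(x/R)+\frac12F((x-1)/R)$, with $F$ smooth and compactly supported, a *profile of scale $R$*. For such profiles,

$$
\|\rho(f)\Omega\|\to0 .
\tag{21}
$$

Energies above $1/(MR)$ contribute $o(1)$ to the squared norm, by (20) with $a=\nabla f$. Lower energies contribute at most $C/M$, by (5).

### 4.2 Decay faster than every power

Fix $p>0$, and put
$$g^*(R)=(1+R)^{-p}\sup_{s\le R}(1+s)^pg(s).$$
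We show that $G_l(R,0)$ and $G_l(0,R)$ are both $o(g^*(R))$. By (6), this gives $g=o(g^*)$, which forces $(1+s)^pg(s)$ to be bounded.

*Spatial direction.* Let $A=S^+_{l,0}S^-_{l,R}$. Take a profile $f$ equal to $1$ on $[-R/4,R/4]$ and supported in $[-R/2,R/2]$. For real times $|t|\le\kappa R$, the Lieb–Robinson bound gives
$$\langle[\rho(f)(t),A]\rangle=\langle A\rangle+O(e^{-\kappa R}).$$
Average this with $R^{-1}\varphi(t/R)$, where $\varphi$ is smooth, even, of integral one, and supported in $[-\kappa,\kappa]$. We obtain
$$|\langle A\rangle|\le\|\rho(f)\Omega\|\big(\|\hat\varphi(RH)A\Omega\|+\|\hat\varphi(RH)A^\dagger\Omega\|\big)+O(e^{-\kappa R}).$$

By (L2) and (8),
$$\|e^{-uRH}A\Omega\|\le C\,g(\min\{u,1\}R)\le C\max\{1,u^{-p}\}\,g^*(R),$$
and the same holds for $A^\dagger$. Also, $|\hat\varphi(RE)|\le C\int_0^\infty u^pe^{-u}e^{-uRE}du$. The two norms in parentheses are therefore at most $Cg^*(R)$. By (21), $G_l(R,0)=o(g^*(R))$.

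*Time direction.* Take a profile $f$ equal to $1$ on $[-\epsilon R,\epsilon R]$ and supported in $[-3\epsilon R,3\epsilon R]$. With imaginary times and time ordering, put $Z=S^-_{l,0}(R)S^+_{l,0}(-R)$.

The function $\langle Z\rho(f)(t)\rangle$ jumps by $\langle Z\rangle$ at $t=-R$. Elsewhere in $[-2R,0]$, its derivative is $-i\langle Zj(\nabla f)(t)\rangle$. Hence

$$
\tfrac12G_l(0,2R)=\langle Z\rho(f)(0)\rangle-\langle Z\rho(f)(-2R)\rangle+i\int_{-2R}^0\langle Z\,j(\nabla f)(t)\rangle\,dt .
\tag{22}
$$

The first term is $\langle v,\rho(f)v\rangle$ with $v=e^{-RH}S^+_{l,0}\Omega$. Here $\|v\|^2\le g(R)$ and $\|H^{1/2}v\|^2\le Cg(R)/R$. By (5), this term is at most $C\sqrt\epsilon\,g(R)$.

The second term is at most $C\|\rho(f)\Omega\|\,g(2R)$, by the Schwarz inequality and (8). It is $o(g(R))$ by (21).

For the third term, split $\nabla f$ into its left and right parts, and let $a$ be either part. Apply (3) with a plane at distance about $\epsilon R/2$ from the origin. By (8), $\langle Z\,\vartheta Z\rangle\le Cg(\epsilon R/2)^2$. If $a'$ is the mirror image of $a$, then by (17) the other factor in (3) is the modulus of
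$$\int\frac{dk}{2\pi}\,\overline{\hat a'(k)}\,\hat a(k)\int\Big(2R-\frac{1-e^{-2RE}}E\Big)\nu_k(dE).$$
The term $2R$ contributes $2RD\sum_xa'_xa_x=0$, since the supports are disjoint. The remainder is $o(1)$ by (20).

Thus $\limsup_RG_l(0,2R)/g^*(2R)\le C_p\sqrt\epsilon$. Since $\epsilon$ is arbitrary, $g$ decays faster than every power.

### 4.3 Exponential decay

**Proposition 9.** *The probability that the loop through a given point leaves the space-time box of radius $r$ around it is at most $Ce^{-\kappa r}$.*

*Proof.* We derive an inequality of Simon's type [19]. A loop leaves a box through a point of its top or bottom, or through a bridge on one of its sides. Deleting the bridge of first exit preserves the connection to its inner end.

Let $\omega$ be counting measure on the top and bottom, plus Lebesgue measure on the sides. Its mass is $O(r)$. Since the conditional intensity is bounded, the exit probability is at most

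$$
C\int G(p,p')\,\omega(dp')\le Cr\,g(r).
\tag{23}
$$

Let $p,q$ be at distance at least $2r+\sqrt r$. Apply the same deletion to both boxes, and use (L2) and (8):
$$G(p,q)\le C\iint G_4(p,p',q',q)\,\omega(dp')\,\omega(dq')\le Cr^2\big[g(r)^2+G(p,q)\,g(\sqrt r)\big].$$
For large $r$, §4.2 lets us absorb the last term on the left. Hence $g(2r+\sqrt r)\le C_1r^2g(r)^2$.

Set $r_{j+1}=2r_j+\lceil\sqrt{r_j}\rceil$ and $\epsilon_j=9C_1r_j^2g(r_j)$. Then $\epsilon_{j+1}\le\epsilon_j^2$ and $r_j\le C2^j$. Choosing $r_0$ with $\epsilon_0<1/2$ shows that $g$ decays exponentially. Now use (23). ∎

## 5. Presence of the hidden orders

In this section we prove the Theorem by expressing the hidden correlations through a height variable.

### 5.1 The height and the long-distance limit

By Proposition 9, all loops are finite. A finite loop crosses time $0$ equally often upward and downward, so its time-zero spins sum to zero.

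Fix $d$. Say that the site $(l,x')$ lies to the right of the line $x$ if $x'\ge x+d_l$. Let $-h^d_x$ be the sum of the time-zero spins to the right of this line, restricted to loops that have time-zero sites on both sides. This is the step height pictured in Ref. 5, and it corresponds to the excess spin of Refs. 13 and 20. It satisfies

$$
\tilde S_x=h^d_{x+1}-h^d_x .
$$

If $|h^d_0|>Cr$, some loop joins the line to a site at distance at least $r$. By Proposition 9, $h_0^d$ has an exponential moment.

The string in (2) equals $e^{i\theta(h^d_r-h^d_0)}$. Mixing and spin-flip symmetry give

$$
\lim_{r\to\infty}\mathcal O_d(\theta,r)=\big|\mathbb E\,\tilde S_0e^{i\theta h^d_0}\big|^2=a_d(\theta)^2,\qquad
a_d(\theta)=-\mathbb E\big[\tilde S_0\sin\theta h^d_0\big].
\tag{24}
$$

The exponential moment makes $a_d$ analytic in a strip around the real axis. By stationarity,
$$a_d'(0)=\mathbb E\big[(h^d_0-h^d_1)h^d_0\big]=\tfrac12\,\mathbb E\,\tilde S_0^2 .$$
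This is positive, because a two-site loop on a leg edge leaving the composite site contributes an independent sign to $\tilde S_0$. Part (a) is proved.

### 5.2 Strict positivity at every angle

Write $h=h^0$ and $\phi_d(\theta)=\mathbb E\,e^{i\theta h^d_0}$, which is real. Let $B$ be a local function of the spins of the upper half. At time zero put
$$\beta=B(\sigma^{\rm up})\,\overline{B(-\sigma^{\rm low})},$$
where the lower half is identified with the upper half by the mirror. Multiplication by $\beta$ acts as $X\mapsto BXB^\dagger$, so it preserves positivity.

**Lemma 10.** *If $\mathbb P(\beta\ne0)>0$, then $\mathbb E[\beta e^{i\theta h_0}]>0$ for every real $\theta$.*

*Proof.* Let a subscript $r$ denote translation by $r$ rungs. The local function $\xi=\beta\,\bar\beta_r\,e^{i\theta(h_0-h_r)}$ corresponds to the positive vector $X=\bar\xi\psi$. By mixing, $\mathbb E\xi\to|\mathbb E\,\beta e^{i\theta h_0}|^2$.

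Suppose that this limit is zero. Lemma 4 then gives $\mathbb E[\xi\,w\,w_r]\to0$ for every inner polynomial $w$. By mixing, the same expression tends to $|\mathbb E\,\beta e^{i\theta h_0}w|^2$. So $\beta e^{i\theta h_0}$ is orthogonal to all inner polynomials.

The height $h_0$ is the $L^2$ limit of $r^{-1}\sum_{0\le x<r}(h_0-h_x)$, so it is a function of the time-zero spins. By (G2), $\beta=0$ almost surely, which is a contradiction. Hence the expectation is nonzero.

For $B=1$, continuity and $\phi_0(0)=1$ now give $\phi_0(\theta)>0$. For general $B$, the inner product of two positive vectors is nonnegative, so $\mathbb E[\beta e^{i\theta(h_0-h_r)}]\ge0$. Letting $r\to\infty$ fixes the sign. ∎

In particular, the bare string converges to $\phi_0(\theta)^2>0$.

Fix $0<\theta<2\pi$, and write $c=\cos(\theta/2)$ and $s=\sin(\theta/2)>0$. If $e_l$ is the $l$th unit vector, then $h_0^{d+e_l}=h_0^d+\sigma_{l,d_l}$. Since $e^{i\theta\sigma}=c+2is\sigma$, we obtain

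$$
2s\,a_d=\sum_{l=1}^n\big(\phi_{d+e_l}-c\,\phi_d\big).
\tag{25}
$$

The function $\phi_d$ is defined on $\mathbb Z^n/\mathbb Z(1,\dots,1)$, and it decays exponentially there. Indeed, $|d_{l+1}-d_l|$ rung edges between the legs $l$ and $l+1$ have exactly one end to the right of the line. A two-site loop on such an edge contributes an independent $\pm\frac12$ to $h^d_0$, and hence a factor $c$ to $\phi_d$. Using every second such edge and (L1), we find
$$|\phi_d|\le\big(1-\kappa(1-|c|)\big)^{\lfloor|d_{l+1}-d_l|/2\rfloor}\qquad\text{for each }l .$$

Suppose that $a_d=0$ for all $d$. The Fourier transform of (25) gives $(\sum_le^{ik_l}-nc)\,\hat\phi(k)=0$ on the torus $\sum_lk_l=0$. The first factor is a trigonometric polynomial that is nonzero at $k=0$, so it is nonzero almost everywhere. Thus $\phi\equiv0$, contrary to $\phi_0>0$. Part (b) is proved.

### 5.3 The angle $\pi$ and the two-leg ladder

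The parity of $2h_x$ is independent of $x$, and hence deterministic by mixing. Odd parity would give $\phi_0(\pi)=0$, so $h_0$ is an integer. The height $h^d_0$ differs from $h_0$ by a signed sum of $\sum_l|d_l|$ spins. If $\sum_ld_l$ is even, then $h_0^d$ is an integer, and (24) gives $a_d(\pi)=0$.

For $n=2$, label $\phi$ and $a$ by $m=d_2-d_1$. The mirror symmetry gives $\phi_m=\phi_{-m}$. Apply Lemma 10 to
$$B=e^{-i\theta\sigma_{1,-1}}-2c+e^{i\theta\sigma_{1,0}}=2is\,(\sigma_{1,0}-\sigma_{1,-1}).$$
Here $\beta\ne0$ whenever both leg edges between the rungs $-1$ and $0$ carry two-site loops. Expanding $\beta$ and using (25), we obtain
$$0<\mathbb E[\beta e^{i\theta h_0}]=(2+4c^2)\phi_0-8c\,\phi_1+2\phi_2=4s\,(a_1-c\,a_0).$$
This proves part (c) and completes the proof of the Theorem. ∎

## 6. Summary

We have proved long-range hidden order for every even-leg Heisenberg ladder at every $J'>0$. The mirror between the middle legs prevents the $4\pi$-twisted ground state from becoming asymptotically orthogonal to the original one. This forces the stiffness to vanish, and the loop sizes then have exponential tails. In this sense the short-range RVB picture holds throughout the antiferromagnetic region.

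For four legs, the RVB order and the string order of Ref. 5 are both positive for all but finitely many angles, and both vanish at $\theta=\pi$. Their difference at a generic angle is therefore one of magnitude only. For two legs, the angle $\pi$ separates them sharply: the RVB order is positive and the string order is zero for every $J'>0$.

The proof gives no numerical values for these orders and does not locate the other exceptional angles. The ferromagnetic region $J'<0$, where the positivity of §3.1 fails, is not covered.
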